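# The coherent cohomology of the Drinfeld tower is admissible in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a finite extension of $\mathbb Q_p$. We prove that the locally analytic representations of $\mathrm{GL}_d(F)$ given by the coherent cohomology of the Drinfeld tower are admissible, for every $F$, every $d$ and every level. This gives a fully faithful functor from finite-dimensional smooth representations of the division algebra to admissible locally analytic representations of $\mathrm{GL}_d(F)$. For $d=2$ and every $F$, we show that it takes absolutely irreducible representations of dimension $>1$ to topologically irreducible ones. The proofs of these results are local and use no integral model of the tower.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite, with ring of integers $O_F$, uniformizer $\varpi$, residue field $\mathbb F_q$ and valuation $v(\varpi)=1$. Let $L=\breve F$ and $\kappa=\overline{\mathbb F}_q$. Fix $d\ge2$. Put $G=\mathrm{GL}_d(F)$, $K=\mathrm{GL}_d(O_F)$ and $\mathfrak g=\mathfrak{gl}_d(F)$. Let $D=D_d$ be the division algebra over $F$ of invariant $1/d$.

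Drinfeld's space $\Omega=\Omega_d\subset\mathbb P^{d-1}_L$ is the complement of the $F$-rational hyperplanes. For a principal congruence subgroup $H\subset O_D^\times$, the Drinfeld covering $\mathcal M_H\to\Omega$ is a $G$-equivariant étale torsor under $D^\times/H$. It is a disjoint union of copies of a $K$-equivariant finite étale covering $\Sigma_H\to\Omega$ with group $O_D^\times/H$.

Let $E/L$ be finite and let $\tau$ be a finite-dimensional smooth $E$-representation of $D^\times$. It defines a $G$-equivariant vector bundle with connection $\mathcal E_\tau$ on $\Omega_E$. We write $\Pi(\tau)$ for the strong dual of $H^0(\Omega,\mathcal E_\tau)$.

Let $\mathcal D(K)$ be the algebra of locally $F$-analytic distributions. A locally analytic representation is *admissible* if its strong dual is a coadmissible $\mathcal D(K)$-module with the canonical topology [ST2].

Pan [P1] used an explicit semistable model of the first covering to construct admissible Banach representations of $\mathrm{GL}_2(\mathbb Q_p)$. Dospinescu and Le Bras [DLB] showed that the de Rham complex of the whole tower realizes the $p$-adic Langlands correspondence for that group. For other groups the tower is a natural local source of candidate representations, and the first question is whether they are admissible.

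### Previous results

* For $\Omega_d$ itself, with homogeneous coefficients, the representations were described by Morita, by Schneider–Teitelbaum [ST1] and by Orlik [O].
* For $d=2$ and $F=\mathbb Q_p$, admissibility and irreducibility at all levels follow from [DLB] and Colmez [C]. Pan [P2] gave a second proof of admissibility.
* For $d=2$, any $F$ and the first covering, admissibility is due to Patel–Schmidt–Strauch [PSS] and Ardakov–Wadsley [AW]. Irreducibility is proved in [AW].
* For $d=2$ and any $F$, Qiu–Su [QS] obtained admissibility at higher level from the completed cohomology of Shimura curves.
* For general $d$, Li–Su–Wu [LSW] proved a different finiteness property, compact presentation. They note that admissibility "is not formal and is not known in general".

### New results

**Theorem A.** *For all $F$, $d$ and $H$, and every algebraic $\mathrm{GL}_d$-equivariant vector bundle $\mathcal F$ on $\mathbb P^{d-1}$, the Fréchet space $H^0(\Sigma_H,\mathcal F)$ is a coadmissible $\mathcal D(K)$-module. Hence the strong duals of $H^0(\mathcal M_H/\varpi^{\mathbb Z},\mathcal F)$ and $H^0(\Omega,\mathcal E_\tau\otimes\mathcal F)$ are admissible locally $F$-analytic representations of $G$.*

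In particular, the de Rham complex of $\Sigma_H$ is a complex of coadmissible modules. Its cohomology is killed by $\mathfrak g$, so it is dual to an admissible smooth representation (compare [DN]).

**Theorem B.**

1. *For all $d$, the contravariant functor $\tau\mapsto\Pi(\tau)$ to admissible locally analytic representations of $G$ is exact and fully faithful.*
2. *If $d=2$ and $\tau$ is absolutely irreducible of dimension $>1$, then $\Pi(\tau)$ is topologically irreducible.*

To my knowledge, Theorem A is new for the coverings of $\Omega_d$ when $d\ge3$, and Theorem B(2) is new for $F\ne\mathbb Q_p$ beyond the first covering. As a consequence, the Breuil–Strauch representations of $\mathrm{GL}_2(F)$ have length exactly two (Corollary 6.3). I do not prove irreducibility or finite length for $d\ge3$.

### Method

We show that the cohomology of $(\mathfrak g,K)$ with coefficients in a Banach representation tensored with $\mathcal O$ stops changing outside a bounded part of $\Sigma_H$ (Theorem 4.1). A Cartan–Serre–Kiehl compactness argument, of a kind also used in [LSW], then gives finite generation.

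Near a boundary stratum, a change of gauge reduces the stabilization to a statement about the relative de Rham cohomology of a projection $\Omega_d\to\Omega_h$, taken modulo a unipotent group $N$. At infinite level the quotient by $N$ is, up to a torsor, a product of two perfectoid spaces over $\kappa$. Such a product behaves like a family of annuli, and its cohomology does not depend on the radii. We prove this last fact with rigid analytic motives.

The product structure and the independence of the radii are modelled on the $\ell$-adic arguments of Fargues–Scholze [FS, §IV.5, §V.3] and on Scholze's motivic version of them. The use of Lubin–Tate coordinates to map the tower to the building goes back to Fargues [Fa].

## 2. The tower near its boundary

All spaces are adic spaces. A real-valued function is evaluated at a point through its rank one generization.

### 2.1. Standard facts

**(G1)** [SS, §1] Let $\Omega(m)$ be the locus where $|\ell(z)|\ge|\varpi|^m|\ell'(z)|$ for all unimodular $F$-linear forms $\ell,\ell'$. These are $K$-stable affinoids forming a Stein exhaustion of $\Omega$. The ratios $\ell'/\ell$ generate a dense subalgebra of $\mathcal O(\Omega(m))$. For large $m$, the $G$-translates of $\Omega(m)$ cover $\Omega$.

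The preimages $\Sigma(m)\subset\Sigma_H$ also form a Stein exhaustion. So restriction of sections of a vector bundle from $\Sigma(m+1)$ to $\Sigma(m)$ has dense image and is a limit of operators of finite rank.

**(G2)** [SW1, §§6–7], [SW2, Lectures 23–24] The limit $\mathcal M_d\sim\varprojlim\mathcal M_H$ is a perfectoid space and a $D^\times$-torsor over $\Omega_d$. For a perfectoid space $T$ over $L$, its $T$-points are the injections
$$s:\mathcal O^d\to\mathcal O(1/d)$$
on the Fargues–Fontaine curve of $(T^\flat,F)$ whose cokernel is a line bundle on the divisor $T$. The image of $s$ in $\Omega_d$ is the line $z=\ker(s|_T)$, and $g\cdot s=s\circ g^{-1}$. We use the same definition for $d=1$. Other conventions differ by $g\mapsto{}^tg^{-1}$, which does not affect our results.

**(G3)** [FF], [FS, §II.2] The sheaf $H^0(\mathcal O(1/d))$ is the universal cover of the formal $O_F$-module over $\kappa$ of dimension one and height $d$. It is the perfectoid open unit disc, with a coordinate $x$ such that $x(\varpi a)=x(a)^{q^d}$. Also $H^0(\mathcal O)=\underline F$, and $H^1(\mathcal O)$ vanishes pro-étale locally and at geometric points. We also use the classification of vector bundles on the curve.

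**(G4)** [St], [Fa] The group $G$ acts transitively on the geometric connected components of $\mathcal M_H$. The kernel $\mathrm{SL}_1(D)$ of the reduced norm fixes each component.

### 2.2. Norms

A *norm* on $F^d$ is a function $\nu:F^d\to\mathbb R\cup\{\infty\}$, finite away from $0$, with
$$\nu(ca)=v(c)+\nu(a),\qquad \nu(a+a')\ge\min(\nu(a),\nu(a')).$$
We give the set of norms the supremum metric.

The lattice $\Lambda=O_F^d$ has a $\nu$-orthogonal basis $f_1,\dots,f_d$. Order it so that the numbers $\mu_i(\nu)=\nu(f_i)$ are nondecreasing. They are the jumps of the filtration that $\nu$ induces on $\Lambda/\varpi\Lambda$. So they depend only on $\nu$, and they are continuous and $K$-invariant. Put
$$\alpha_i=\mu_{i+1}-\mu_i\qquad(1\le i<d).$$
The dual norm is $\nu^\vee(\ell)=\min_i\big(v(\ell(f_i))-\mu_i\big)$.

At a rank one geometric point, (G3) gives a norm on $H^0(\mathcal O(1/d))$:
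$$\nu_d(a)=\log_{q^d}\big(-\log|x(a)|\big).$$
A point $s$ of $\mathcal M_d$ therefore gives a norm $\nu_s=\nu_d\circ s$ on $F^d$. The map $s\mapsto\nu_s$ is $G$-equivariant. It is continuous because $\Lambda\smallsetminus\varpi\Lambda$ is compact.

The group $O_D^\times$ preserves $|x|$, and a uniformizer of $D$ raises $|x|$ to the $q$-th power. So $D^\times$ changes $\nu_s$ only by additive constants. Thus the $\alpha_i$ descend to continuous $K$-invariant functions on $\Omega$.

**Lemma 2.1.** *There is a constant $c$ with the following property. For each rank one geometric point $s$, and each vector $z$ spanning its image in $\Omega$, there is $t\in\mathbb R$ with*
$$|v(\ell(z))-\nu_s^\vee(\ell)-t|\le c\qquad\text{for all }\ell\ne0.$$
*In particular, a subset of $\Omega$ on which all $\alpha_i$ are bounded lies in some $\Omega(m)$.*

*Proof.* The first assertion is invariant under $G\times D^\times$. By (G1) we may therefore assume that $s$ lies in a fixed quasi-compact set and that $z$ is unimodular. Then both $\ell\mapsto v(\ell(z))$ and $\nu_s^\vee$ are at bounded distance from the standard norm. The second assertion follows because $-\mu_d\le\nu^\vee(\ell)\le-\mu_1$ for unimodular $\ell$. ∎

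### 2.3. The region where one gap is large

Fix $1\le k<d$ and $n\ge1$, and put $h=d-k$. Write $F^d=F^k\oplus F^h$ and $\Lambda=\Lambda'\oplus\Lambda''$ using the first $k$ and the last $h$ coordinates. Put
$$N=1+\mathrm{Hom}(F^h,F^k),\qquad N_n=1+\varpi^n\mathrm{Hom}(\Lambda'',\Lambda').$$
Let $K'\subset K$ be the stabilizer of $\Lambda''+\varpi^n\Lambda$. It contains $N_n$.

For a norm $\nu$, let $\nu'$ be its restriction to $F^k$ and $\nu''$ the quotient norm on $F^d/F^k=F^h$. Put
$$\delta(\nu)=\mu_1(\nu'')-\mu_k(\nu').$$
These three data are $N$-invariant. Let $\mathcal R$ be the set of norms such that $\delta>n-1$ and the decomposition $F^k\oplus uF^h$ is orthogonal for some $u\in N_n$.

**Lemma 2.2.**

1. *For $\nu\in\mathcal R$, the sequence $\mu(\nu)$ is the concatenation of $\mu(\nu')$ and $\mu(\nu'')$. In particular $\alpha_k=\delta$.*
2. *$\{\delta>n-1\}=\bigsqcup_{u\in N/N_n}u\mathcal R$.*
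3. *$\mathcal R$ is open and $K'$-stable, and $\{\alpha_k>n-1\}=\bigsqcup_{g\in K/K'}g\mathcal R$.*
4. *There is an integer $c_0\ge 0$, independent of $n$ and $k$, such that $\nu_s\in\mathcal R$ implies $|z_i|\le|\varpi|^{n-c_0}\max_j|z_j|$ for all $i\le k$.*

*Proof.* (1) The decomposition $\Lambda=\Lambda'\oplus u\Lambda''$ is orthogonal, and $\delta>0$.

(2) The subspace $F^k$ has an orthogonal complement, which equals $uF^h$ for some $u\in N$. Two such complements differ by a map $\phi:F^h\to F^k$ with $\nu'(\phi a)\ge\nu''(a)$. If $\delta>n-1$ and $a\in\Lambda''$, this gives $\nu'(\phi a)>\mu_k(\nu')+n-1$, so $\phi a\in\varpi^n\Lambda'$. Thus $u$ is unique modulo $N_n$.

(3) Suppose $\alpha_k(\nu)>n-1$. For $\mu_k+n-1<t<\mu_{k+1}$ we have
$$\Lambda_\nu:=\varpi^n\Lambda+\{a\in\Lambda:\nu(a)\ge t\}=\varpi^n\Lambda+\langle f_{k+1},\dots,f_d\rangle .$$
So $\nu\mapsto\Lambda_\nu$ is a locally constant $K$-equivariant map to $K/K'$. We show that its fibre over $\Lambda''+\varpi^n\Lambda$ is $\mathcal R$.

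The fibre contains $\mathcal R$ by (1). Conversely, let $\nu$ lie in the fibre. Then $\langle f_{k+1},\dots,f_d\rangle=u\Lambda''$ with $u\in N_n$. Hence $\Lambda'$ is the graph of an $O_F$-linear map $\langle f_1,\dots,f_k\rangle\to\langle f_{k+1},\dots,f_d\rangle$. This map strictly increases $\nu$, because $\mu_{k+1}>\mu_k$. So $F^k$ is orthogonal to $uF^h$ and has jumps $\mu_1,\dots,\mu_k$. Thus $\nu\in\mathcal R$.

(4) Choose the $f_j$ in $\Lambda'$ for $j\le k$ and in $u\Lambda''$ for $j>k$. Let $e_i^*$ be the coordinate forms. For $i\le k<j$ we have $e_i^*(f_j)\in\varpi^nO_F$. Hence
$$\nu^\vee(e_i^*)\ge\min(-\mu_k,\,n-\mu_d)\ge n-1-\mu_d .$$
Also $\min_j\nu^\vee(e_j^*)=-\mu_d$. By Lemma 2.1, any $c_0\ge2c+1$ works. ∎

### 2.4. The quotient by $N$ is a product

Let $\mathrm{pr}:\Omega_d\to\Omega_h$ be the projection $z\mapsto[z_{k+1}:\dots:z_d]$. Let $Y$ be the functor on perfectoid spaces over $\kappa$ that classifies exact sequences
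$$0\to\mathcal O^k\xrightarrow{s'}\mathcal O(1/d)\xrightarrow{f}\mathcal O(1/h)\to0 .$$
Its definition involves no untilt. Write $Y\times\mathcal M_h$ for the perfectoid space $Y\times_\kappa\mathcal M_h^\flat$, and also for its untilt over $\mathcal M_h$.

**Lemma 2.3.** *$Y$ is a separated perfectoid space. There is a natural $D_d^\times\times D_h^\times$-equivariant pro-étale $N$-torsor over $\mathcal M_h$,*
$$W:=\mathcal M_d\times_{\Omega_h}\mathcal M_h\longrightarrow Y\times\mathcal M_h .$$

*Proof.* Take $k$ sections of $\mathcal O(1/d)$ at a geometric point that are linearly independent over $F$. The saturated subbundle they span is proper, so it has degree $\le0$. It is generically generated by sections, so its slopes are $\ge0$. It is therefore trivial, and the sections form a basis of it. The quotient has rank $h$, degree one and positive slopes, so it is $\mathcal O(1/h)$.

By [FS, §III.4], $Y$ is thus a $D_h^\times$-torsor over the locus of linearly independent $k$-tuples. By (G3) and the compactness of $\mathbb P^{k-1}(F)$, this locus is open in a perfectoid open polydisc over $\kappa((x_1^{1/p^\infty}))$. So $Y$ is a separated perfectoid space [Sch, Lemma 10.13].

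For $s\in\mathcal M_d$ with image $z$, the bundle $\mathcal O(1/d)/s(\mathcal O^k)$ is the modification of $\mathcal O^h$ defined by $\mathrm{pr}(z)$. So a point of $W$ is a point $s$ together with an isomorphism of this bundle with $\mathcal O(1/h)$. This gives $y=(s',f)\in Y$ and $s''\in\mathcal M_h$.

The fibre over $(y,s'')$ consists of the lifts of $s''$ through $f$. By (G3), these form a torsor under $\mathrm{Hom}(\mathcal O^h,\mathcal O^k)=\underline N$. ∎

Let $\xi$ be the $x$-coordinate of the first section of $s'$, and $\eta$ that of the first section of $s''$. They are topologically nilpotent units on $Y$ and $\mathcal M_h^\flat$. On the product put
$$\rho=\log|\eta|/\log|\xi| .$$
For a point of $W$, the norm $\nu_s'=\nu_d\circ s'$ comes from $y$. Rescaling the absolute value changes it by an additive constant. So the gaps $\alpha_i(\nu'_s)$, for $i<k$, are continuous functions on $Y$.

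**Lemma 2.4.** *There are continuous real functions $\gamma_1$ on $Y$ and $\gamma_2$ on $\mathcal M_h$ with the following property. Put $\delta^*=\log_{q^h}\rho+\gamma_1+\gamma_2$. Then, on $W$ and for every integer $b$,*
$$\alpha_i(\nu_s'')<b\iff\alpha_i(\nu_{s''})<b,$$
$$\delta(\nu_s)<b\iff\delta^*<b,\qquad \delta(\nu_s)>b\iff\delta^*>b .$$

*Proof.* Work at a geometric point whose field $C$ has value group $\mathbb R_{>0}$. By (G3), $f$ induces a surjective $F$-linear map of perfectoid open unit discs, with kernel $s'(F^k)$. It is given by a nonzero series $\sum_{i>0}f_ix^i$ with exponents in $\mathbb Z[1/p]$. The Gauss norm $|f|_r=\max|f_i|r^i$ is continuous and strictly increasing in $r$.

We claim that $f$ maps the $C$-points of the closed disc of radius $r$ onto those of the closed disc of radius $|f|_r$. Let $|a|\le|f|_r$. After rescaling, $f-a$ has nonconstant reduction, so it is not a unit on the closed disc of radius $r$. It thus has a zero there over an extension of $C$. The fibre $f^{-1}(a)$ is a coset of $s'(F^k)$ and contains a $C$-point. So this zero is a $C$-point, which proves the claim.

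Hence $f(\{\nu_d\ge t\})=\{\nu_h\ge\theta(t)\}$ for a continuous strictly increasing function $\theta$. Since $f$ is $F$-linear, $\theta(t+1)=\theta(t)+1$. By the definition of the quotient norm,
$$\nu_{s''}=\theta\circ\nu_s'',\qquad\text{so}\qquad \mu_i(\nu_{s''})=\theta(\mu_i(\nu_s'')).$$
The function $\theta$ preserves inequalities of the form $t<t'+b$ with $b\in\mathbb Z$. So the three equivalences hold with
$$\delta^*=\mu_1(\nu_{s''})-\theta(\mu_k(\nu_s')).$$

This function has the required form, with
$$\gamma_2=\mu_1(\nu_{s''})-\log_{q^h}(-\log|\eta|),\qquad \gamma_1=\log_{q^h}\frac{\log|\xi|}{\log|f|_{r(y)}} .$$
Here $r(y)$ is the minimum of $|x(s'(a))|$ over primitive $a\in\Lambda'$. The function $\gamma_1$ is unchanged by rescaling the absolute value, so it is a function on $Y$. It is continuous because, over an affinoid of $Y$ and on a closed subdisc, $f$ is a uniform limit of finite sums. ∎

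## 3. Cohomology of a product of perfectoid spaces

### 3.1. The results on motives that we use

Let $\mathrm{RigDA}(S)$ be the category of étale rigid analytic motives over $S$ with rational coefficients [AGV], [LBV]. It is a presentable stable monoidal category, with pullback functors. For $\mathcal A\in\mathrm{RigDA}(S)$ and $X\to S$, put
$$\mathcal A^i(X)=\mathrm{Hom}_{\mathrm{RigDA}(X)}(\mathbf 1,\mathcal A|_X[i]).$$

The spaces to which we apply this are quasi-compact and quasi-separated (qcqs). Each is a smooth rigid space, a perfectoid space, or smooth over a perfectoid space. They have finite Krull dimension, as [LBV] requires, and we assume this throughout the section. For open subspaces of $Y\times\mathcal M_h$ it holds by Lemma 2.3, since $W$ is pro-étale over $\Omega_d$.

**(M1)** The groups $\mathcal A^i$ satisfy Mayer–Vietoris and are invariant under product with the closed unit disc $\mathbb B$. For a finite étale $\Gamma$-torsor $X'\to X$ we have $\mathcal A^i(X)=\mathcal A^i(X')^\Gamma$. A space $X$ smooth over a base has a motive $M(X)$, compatible with base change, and $\mathcal A^i(X)=\mathrm{Hom}(M(X),\mathcal A[i])$ over that base. These properties are part of the construction [AGV, §2].

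**(M2)** (Continuity; [AGV, Theorem 2.8.15].) Suppose that $X\sim\varprojlim X_j$ for a cofiltered system. This means that $|X|=\varprojlim|X_j|$ and that the residue fields of the $X_j$ have dense union in those of $X$. Then $\mathcal A^i(X)=\varinjlim\mathcal A^i(X_j)$.

With (M1), this shows that for a profinite étale $\Gamma$-torsor $X'\to X$, the $\Gamma$-module $\mathcal A^i(X')$ is smooth with invariants $\mathcal A^i(X)$.

**(M3)** (Tilting; Vezzani, [LBV, §5].) For perfectoid $X$ there are monoidal equivalences $\mathrm{RigDA}(X)\simeq\mathrm{RigDA}(X^\flat)$, compatible with pullback.

**(M4)** (Good reduction; Ayoub, [AGV, Proposition 3.7.17 and Theorem 3.7.21].) Let $C$ be a complete algebraically closed nonarchimedean field. Then $\mathrm{RigDA}(C)$ is generated under colimits, shifts and Tate twists by the motives of generic fibres of smooth affine formal $O_C$-schemes.

**(M5)** (De Rham realization; [LBV, §4].) Let $S$ be a smooth affinoid over $L$. There is a contravariant functor on $\mathrm{RigDA}(S)$, taking colimits to limits, that sends $M(X)$ to the relative overconvergent de Rham complex of $X/S$. Suppose that $X$ is a quasi-compact open in a space smooth and partially proper over $S$. Then this complex is, functorially, the colimit of $R\Gamma(X',\Omega^\bullet_{X'/S})$ over the strict neighbourhoods $X'$ of $X$ relative to $S$.

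### 3.2. Independence of the radii

Let $P$ and $S$ be qcqs perfectoid spaces over $\kappa$, with topologically nilpotent units $\xi$ and $\eta$. For an interval $I=[i_0,i_1]\subset\mathbb R_{>0}$ with rational endpoints, put
$$(P\times S)_I=\{|\xi|^{i_1}\le|\eta|\le|\xi|^{i_0}\}\subset P\times_\kappa S .$$
This is a qcqs perfectoid space, affinoid if $P$ and $S$ are.

**Lemma 3.1.** *For $\mathcal A\in\mathrm{RigDA}(S)$ and nonempty $I\subset I'$, the restriction $\mathcal A^i((P\times S)_{I'})\to\mathcal A^i((P\times S)_I)$ is bijective.*

*Proof.* By Mayer–Vietoris we may assume that $P$ and $S$ are affinoid. Let $C$ be a completed algebraic closure of $\kappa((\xi))$. Base change from $\kappa((\xi^{1/p^\infty}))$ to $C$ is a profinite étale torsor. So by (M2) we may assume that $P$ lies over $C$.

Put $A_I=(\mathrm{Spa}\,C\times S)_I$, so that $(P\times S)_I=P\times_CA_I$. Call an affinoid $T$ over $C$ *good* if
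$$\mathcal A^i(T\times_CA_{I'})\to\mathcal A^i(T\times_CA_I)$$
is bijective for all $\mathcal A$ and $i$. We must show that $P$ is good.

*Step 1: affinoids with good reduction are good.* Smooth affine schemes have no nontrivial deformations. So such an affinoid is the constant family attached to a smooth affine $\kappa$-scheme $T_0$.

Every finite extension of $\kappa((\xi))$ has the form $\kappa((\xi'))$, with $|\xi|=|\xi'|^e$. Hence $A_I\sim\varprojlim A_I(\xi')$, where
$$A_I(\xi')=\{|\xi'|^{ei_1}\le|\eta|\le|\xi'|^{ei_0}\}\subset\mathbb P^1_S$$
is an ordinary annulus over $S$ with coordinate $\xi'$. By (M2) it suffices to compare $T_0\times A_{I'}(\xi')$ with $T_0\times A_I(\xi')$.

After a finite étale Kummer cover of $S$, the radii of both annuli are absolute values of units on $S$. Each annulus is then the intersection of two closed discs that cover $\mathbb P^1_S$. The discs for $I$ lie in the discs for $I'$. Disc invariance and the two Mayer–Vietoris sequences give the claim.

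*Step 2: smooth affinoids are good.* Consider the motives $M\in\mathrm{RigDA}(C)$ for which
$$\mathrm{Hom}(M|_{A_{I'}},\mathcal A|_{A_{I'}}[i])\to\mathrm{Hom}(M|_{A_I},\mathcal A|_{A_I}[i])$$
is bijective for all $\mathcal A$ and $i$. They are closed under colimits, shifts and Tate twists. By Step 1 and (M4), every motive has this property.

*Step 3: $P$ is good.* The perfection of a smooth affinoid is the limit of its Frobenius twists, so it is good by (M2).

For a finite set $\Phi\subset\mathcal O^+(P)$, map $P$ to the perfectoid closed polydisc over $C$ with coordinates $\Phi$. Consider the rational subsets that contain the image. As $\Phi$ varies they form a cofiltered system $(P_j)$ of perfections of smooth affinoids.

The map $\varinjlim\mathcal O^+(P_j)\to\mathcal O^+(P)$ is surjective. If a function on $P_j$ is bounded by $|\xi|^m$ on $P$, then it satisfies the same bound on a smaller member of the system. So $\mathcal O^+(P)$ is the $\xi$-adic completion of the colimit. Hence $P\times_CA_I\sim\varprojlim P_j\times_CA_I$, and likewise for $I'$. Now apply (M2). ∎

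We use the abelian category of pro-vector spaces. A map of pro-systems is an isomorphism exactly when its kernel and cokernel are pro-zero. An equivariant map of systems of smooth representations of a profinite group that is a pro-isomorphism remains one on invariants.

**Proposition 3.2.** *Let $S,\eta,\mathcal A$ be as above. Let $Y'$ be a quasi-separated perfectoid space over $\kappa$ with a topologically nilpotent unit $\xi$. Let $\gamma_1$ and $\gamma_2$ be continuous real functions on $Y'$ and $S$, and put $\delta^*=\log_{q^h}\rho+\gamma_1+\gamma_2$ on $Y'\times S$. Fix $a<b<b'$, and put $U_b=\{a<\delta^*<b\}$. Then restriction*
$$(\mathcal A^i(V'))_{V'\subset U_{b'}}\longrightarrow(\mathcal A^i(V))_{V\subset U_b}$$
*is an isomorphism of pro-systems indexed by the quasi-compact opens.*

*Proof.* Let $V_0\subset U_b$ and $V_0'\subset U_{b'}$ be quasi-compact opens. Choose $0<\epsilon<(b-a)/6$ such that $a+3\epsilon<\delta^*<b-3\epsilon$ on $V_0$, and likewise on $V_0'$ with $b'$.

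Cover $V_0\cup V_0'$ by finitely many products $P_j\times S_j$ of affinoid opens, on each of which $|\gamma_1+\gamma_2-g_j|<\epsilon$ for a constant $g_j$. Choose intervals $I_j\subset I_j'$ with rational endpoints such that
$$[a+2\epsilon,\,b-2\epsilon]\subset g_j+\log_{q^h}I_j\subset[a+\epsilon,\,b-\epsilon],$$
and likewise for $I_j'$ with $b'$. Put
$$V=\bigcup_j(P_j\times S_j)_{I_j},\qquad V'=\bigcup_j(P_j\times S_j)_{I'_j}.$$
Then $V_0\subset V\subset U_b$ and $V_0'\subset V'\subset U_{b'}$.

Suppose that several of the $P_j\times S_j$ share a point, at which $\gamma_1+\gamma_2=g$. Then all the corresponding intervals $\log_{q^h}I_j$ contain $(a+b)/2-g$. So Lemma 3.1 applies to every intersection of members of the two covers. By Mayer–Vietoris, $\mathcal A^i(V')\to\mathcal A^i(V)$ is bijective. Such pairs $V\subset V'$ are cofinal, which proves the proposition. ∎

## 4. Stabilization

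Each affinoid $V\subset\mathcal M_H$ is stable under an open subgroup of $K$ that acts on $\mathcal O(V)$ by a power series converging in operator norm. Indeed, let $\mathbb K$ be a small affinoid neighbourhood of $1$ in $\mathrm{GL}_d$. Since $\mathcal M_H\to\Omega$ is étale and $V$ is quasi-compact, the action map $\mathbb K\times V\to\Omega$ lifts to $V$. For the same reason, the lift agrees with the given action near $1$.

Let $B$ be an $L$-Banach space of countable type, with an action of $K$ that is locally $F$-analytic for the operator norm. Fix $w\in\mathbb Z$. On $\mathcal M_H$ consider the Chevalley–Eilenberg complex for the diagonal action,
$$\mathcal C=C^\bullet\big(\mathfrak g,\;B\widehat\otimes\mathcal O(w)\big).$$
Its terms are acyclic on affinoids. So its hypercohomology on a quasi-compact open $V$ is computed by a Čech complex of Banach spaces.

A compact open subgroup stabilizing $V$ acts on $\mathbb H^i(V,\mathcal C)$ through a finite quotient. To see this, note that $X\in\mathfrak g$ is null-homotopic by Cartan's formula. For small $X$, so is
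$$\exp(X)-1=X\sum_{j\ge0}X^j/(j+1)! .$$
The same argument applies to the actions of $N_n$ on the auxiliary complexes below, since the Cartan homotopies preserve the filtrations we use. Thus taking invariants is exact on all the cohomology groups that occur.

For an open $U$, let $\mathbf H^i(U,\mathcal C)$ be the pro-system of the groups $\mathbb H^i(V,\mathcal C)$, where $V\subset U$ runs over the quasi-compact opens. If a compact group stabilizes $U$, the stable $V$ are cofinal, so we may take invariants. These pro-systems satisfy Mayer–Vietoris.

For $\mathbf b=(b_1,\dots,b_{d-1})\in\mathbb Z_{>0}^{d-1}$, put
$$U(\mathbf b)=\{\alpha_i<b_i\text{ for all }i\}\subset\mathcal M_H .$$

**Theorem 4.1.** *There is an integer $n$, depending on $B$, such that restriction*
$$\mathbf H^i(U(\mathbf b'),\mathcal C)^K\to\mathbf H^i(U(\mathbf b),\mathcal C)^K$$
*is an isomorphism for all $i$ whenever $b'_j\ge b_j\ge n$ for all $j$.*

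*Proof.* For $i<l$, let $X_{il}$ be the operator on $B$ given by the elementary matrix $E_{il}\in\mathfrak g$. Choose $n>c_0$ so large that
$$\|\varpi^{n-c_0}X_{il}\|<|p|^{1/(p-1)}$$
and $1+tE_{il}$ acts by $\exp(tX_{il})$ for all $t\in\varpi^nO_F$. It suffices to treat the case where $\mathbf b'$ is obtained by increasing one coordinate $b_k$ by $1$. We use the notation of §§2.3–2.4 for this $k$.

*Step 1: reduction to $N_n$.* For $b\in\{b_k,b_k+1\}$ put
$$U^\circ_b=\{n-1<\alpha_k<b,\ \ \alpha_i<b_i\text{ for }i\ne k\}.$$
We have $U(\mathbf b')=U(\mathbf b)\cup U^\circ_{b_k+1}$, and these two opens meet in $U^\circ_{b_k}$. By Mayer–Vietoris it suffices to compare $U^\circ_{b_k+1}$ with $U^\circ_{b_k}$. Below, "independent of $b$" means that restriction from $b_k+1$ to $b_k$ is a pro-isomorphism in every degree.

Let $R_b\subset U_b^\circ$ be the open subset where $\nu_s\in\mathcal R$. By Lemma 2.2(3),
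$$\mathbf H^i(U_b^\circ,\mathcal C)^K=\mathbf H^i(R_b,\mathcal C)^{K'}.$$
Averaging makes this a natural direct summand of $\mathbf H^i(R_b,\mathcal C)^{N_n}$. It suffices to show that the latter is independent of $b$.

*Step 2: reduction to $\mathfrak n=\operatorname{Lie}N$ and an affinoid base.* The Hochschild–Serre filtration for the subalgebra $\mathfrak n\subset\mathfrak g$ is $N_n$-stable. Its graded pieces are shifts of
$$C^\bullet\big(\mathfrak n,\ \wedge^a(\mathfrak g/\mathfrak n)^*\otimes B\widehat\otimes\mathcal O(w)\big).$$
The group $N$ acts unipotently on $\wedge^a(\mathfrak g/\mathfrak n)^*$. So we may replace $\mathcal C$ by $\mathcal C'=C^\bullet(\mathfrak n,B\widehat\otimes\mathcal O(w))$.

By Lemmas 2.2(1) and 2.4, the $N$-invariant map $\mathrm{pr}$ sends $R_b$ into
$$\Omega''=\{\alpha_i<b_{k+i}\text{ for }1\le i<h\}\subset\Omega_h .$$
Every quasi-compact open of $R_b$ lies over a quasi-compact open of $\Omega''$. By Mayer–Vietoris we may therefore replace $R_b$ by the preimage $R_{b,S}$ of an affinoid $S\subset\Omega''$. We may also assume that there is $j>k$ with $|z_l|\le|z_j|$ on $S$ for all $l>k$.

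*Step 3: change of gauge.* Put $t_i=z_i/z_j$. In this step the indices satisfy $i\le k<l$. The $t_l$ are functions on $S$ bounded by $1$. The $t_i$ are étale coordinates on $R_{b,S}$ over $S$. By Lemma 2.2(4), they have supremum norm at most $|\varpi|^{n-c_0}$.

Trivialize $\mathcal O(w)$ by the $N$-invariant section $z_j^w$. An element $u=1+\sum u_{il}E_{il}$ of $N_n$ moves points by $t_i\mapsto t_i+\sum_lu_{il}t_l$. It acts on a $B$-valued function $\varphi$ by
$$u\varphi=\exp\Big(\sum u_{il}X_{il}\Big)(\varphi\circ u^{-1}).$$
The $X_{il}$ commute with each other. By the choice of $n$, the substitution
$$\varphi=\exp\Big(\sum_it_iX_{ij}\Big)\psi$$
is an automorphism of the sheaf $B\widehat\otimes\mathcal O$ on $R_{b,S}$. Put $Z_{il}=X_{il}-t_lX_{ij}$. In terms of $\psi$, the action becomes
$$u\psi=\exp\Big(\sum u_{il}Z_{il}\Big)(\psi\circ u^{-1}).\tag{4.1}$$
In particular $E_{ij}$ acts by $-\partial/\partial t_i$, and $E_{il}-t_lE_{ij}$ acts by $Z_{il}$ for $l\ne j$.

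These elements form an $\mathcal O(S)$-basis of $\mathfrak n\otimes\mathcal O(S)$, and they act $\mathcal O(S)$-linearly. So $\mathcal C'$ is the total Koszul complex of the commuting operators $Z_{il}$, $l\ne j$, on the relative de Rham complex
$$B\widehat\otimes\Omega^\bullet_{R_{b,S}/S}.$$

Each $Z_{il}$ is null-homotopic on this Koszul complex. Hence the exponential in (4.1) is homotopic to the identity. On cohomology we may therefore replace (4.1) by the action $\psi\mapsto\psi\circ u^{-1}$. Filtering by Koszul degree, we are reduced to the complex $B\widehat\otimes\Omega^\bullet_{R_{b,S}/S}$, with $N_n$ now acting trivially on $B$.

*Step 4: passage to motives.* As a Banach space, $B$ is a direct summand of $\mathcal O(\mathbb B)$. So we may take $B=\mathcal O(\mathbb B)$.

Compose the realization (M5) over $S\times\mathbb B$ with pullback from $S$, and take the underlying complex of vector spaces. This functor takes colimits to limits, so it is represented by some $\mathcal A\in\mathrm{RigDA}(S)$.

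The open $R_b\subset\mathcal M_H$ is stable under specialization, so $R_{b,S}$ is partially proper over $S$. Each of its quasi-compact opens therefore has a quasi-compact strict neighbourhood over $S$. Thus ordinary and overconvergent relative de Rham cohomology define the same pro-system. It remains to show that
$$\big(\mathcal A^i(X)^{N_n}\big)_{X\subset R_{b,S}}\tag{4.2}$$
is independent of $b$, where $X$ runs over the $N_n$-stable quasi-compact opens.

*Step 5: passage to infinite level.* The preimage of $S$ in $\mathcal M_h$ is a disjoint union of copies of an $O_{D_h}^\times$-torsor $\widetilde S\to S$. Put $\Gamma=H\times O_{D_h}^\times$. Let $\widetilde R_b$ be the preimage of $R_{b,S}$ in $\mathcal M_d\times_{\Omega_h}\widetilde S$. It is a $\Gamma$-torsor over $R_{b,S}$.

Let $Y'\subset Y$ be the open subset where $\alpha_i(\nu')<b_i$ for all $i<k$. By Lemmas 2.2(1), 2.2(2), 2.3 and 2.4, the space $\widetilde R_b$ is also an $N_n$-torsor over
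$$U_b=\{n-1<\delta^*<b\}\subset Y'\times\widetilde S .$$

For $X$ as in (4.2), let $\widetilde X\subset\widetilde R_b$ be its preimage and put $V=\widetilde X/N_n$. This is a bijection between such $X$ and the $\Gamma$-stable quasi-compact opens $V\subset U_b$. By (M2),
$$\mathcal A^i(X)^{N_n}=\mathcal A^i(\widetilde X)^{\Gamma\times N_n}=\mathcal A^i(V)^\Gamma ,$$
and $\Gamma$ acts smoothly on $\mathcal A^i(V)$.

By (M3) and Proposition 3.2, the system $(\mathcal A^i(V))_{V\subset U_b}$ is independent of $b$. So is its system of $\Gamma$-invariants, which is (4.2). ∎

## 5. Proof of Theorem A

The bundle $\mathcal F$ is an equivariant quotient of $V_0\otimes\mathcal O(w)$ for some algebraic representation $V_0$ and some $w$. Since $\Sigma=\Sigma_H$ is Stein, the induced map on global sections is surjective. Quotients of coadmissible modules by closed submodules are coadmissible [ST2, Lemma 3.6]. So we may assume $\mathcal F=V_0\otimes\mathcal O(w)$. Put $M=\mathcal F(\Sigma)$.

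By [ST2, Theorem 5.1], there is a Fréchet–Stein presentation $\mathcal D(K)=\varprojlim\mathcal D_r$. Here the $\mathcal D_r$ are noetherian Banach algebras of countable type, and $L[K]$ is dense in each of them.

Let $M_r$ be the quotient of $\mathcal D_r\widehat\otimes M$ by the closed span of the elements $ag\otimes f-a\otimes gf$, for $g\in K$. Every continuous $K$-equivariant map from $M$ to a Banach $\mathcal D_r$-module extends uniquely to a continuous $\mathcal D_r$-linear map on $M_r$.

**Proposition 5.1.** *$M_r$ is a finitely generated $\mathcal D_r$-module.*

*Proof.* Apply Theorem 4.1 to $B=\mathcal D_r\otimes V_0$, where $g\in K$ acts on $\mathcal D_r$ by right multiplication by $g^{-1}$. All the complexes are then complexes of left $\mathcal D_r$-modules.

Put $C_m=\mathcal D_r\widehat\otimes\mathcal F(\Sigma(m))$. In top degree, the $K$-invariant cohomology of $\mathcal C$ on $\Sigma(m)$ is
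$$P_m=(C_m/\mathfrak gC_m)_K=\operatorname{coker}(\partial:C_m^{\oplus e}\to C_m).$$
The components of $\partial$ are a basis of $\mathfrak g$ and the operators $g-1$, for $g$ in a finite set of topological generators of $K$. Put $P=\varprojlim P_m$.

The subspace $\Sigma\subset\mathcal M_H$ is open, closed and $K$-stable, and the opens $U(\mathbf b)\cap\Sigma$ exhaust it. By Theorem 4.1, the pro-system $(P_m)$ therefore maps isomorphically to the corresponding system for $U(n,\dots,n)\cap\Sigma$. By Lemma 2.1, this last open lies in some $\Sigma(m_0)$. So the identity of the pro-system $(P_m)$ factors through the constant system $P_{m_0}$. This has two consequences:

* $P\to P_{m_0}$ is injective;
* there is $m_1\ge m_0$ such that $P_m\to P_{m_0}$ has image $P$ for all $m\ge m_1$.

Consider the Banach module
$$Z=\{(a,b)\in C_{m_1}\oplus C_{m_0}^{\oplus e}:\ a|_{\Sigma(m_0)}=\partial b\}.$$
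The cokernel of the projection $Z\to C_{m_1}$ is $P$. By the second consequence, the map
$$Z\oplus C_{m_1+1}\to C_{m_1}$$
is surjective.

By (G1), the restriction $C_{m_1+1}\to C_{m_1}$ is a limit, in operator norm, of $\mathcal D_r$-linear maps with finitely generated image. A small perturbation of a surjection of Banach spaces is surjective. So we may replace the restriction by one of these maps. This shows that $P$ is finitely generated.

Finally, let $a$ lie in the kernel of $\mathcal D_r\widehat\otimes M\to P$. On each $\Sigma(m)$ it lies in the image of $\partial$. Since $M$ is dense in $\mathcal F(\Sigma(m))$, the element $a$ lies in the closure of $\partial\big((\mathcal D_r\widehat\otimes M)^{\oplus e}\big)$. Hence $a$ maps to zero in $M_r$. So $M_r$ is a quotient of a submodule of $P$, and it is finitely generated because $\mathcal D_r$ is noetherian. ∎

By the open mapping theorem, the topology on $M_r$ is its canonical Banach topology. For a transition map $\mathcal D_{r'}\to\mathcal D_r$, the modules $\mathcal D_r\otimes_{\mathcal D_{r'}}M_{r'}$ and $M_r$ have the same universal property among finitely generated $\mathcal D_r$-modules. So they are isomorphic, and $\widehat M=\varprojlim M_r$ is coadmissible.

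The natural map $\iota:M\to\widehat M$ is continuous. It has dense image because $L[K]$ is dense in $\mathcal D_r$.

The action of $K$ on $\mathcal F(\Sigma(m))$ is locally analytic for the operator norm. It therefore makes $\mathcal F(\Sigma(m))$ a Banach $\mathcal D_r$-module for some $r$. So $M\to\mathcal F(\Sigma(m))$ extends continuously to $\widehat M$. These extensions are compatible by density, and they give a continuous map $\sigma:\widehat M\to M$ with $\sigma\iota=1$. Then $\iota\sigma$ is the identity on a dense subspace, hence everywhere.

Thus $M\cong\widehat M$ topologically, and $M$ is coadmissible. The other spaces in Theorem A are $K$-equivariant direct summands of finite sums of copies of $H^0(\Sigma_H,\mathcal F)$, after a finite extension of scalars. This proves Theorem A. ∎

## 6. Proof of Theorem B

Write $M_\tau=H^0(\Omega,\mathcal E_\tau)$. Let $\mathcal O_{\rm rat}\subset\mathcal O(\Omega_E)$ be the dense subalgebra generated by the ratios of rational linear forms. The Lie algebra $\mathfrak g$ acts on $\mathcal E_\tau$ through the connection.

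**Lemma 6.1.** *Let $t_1,\dots,t_{d-1}$ be coordinates on a standard affine chart of $\mathbb P^{d-1}$. A $\mathfrak g$-linear map $\phi$ between two modules over the Weyl algebra of this chart commutes with each $t_i$.*

*Proof.* Put $\vartheta=\sum t_j\partial_j$. The vector fields $\partial_j$, $t_i\partial_j$ and $t_i\vartheta$ all come from $\mathfrak g$. For any element $f$,
$$(d-1)f=\sum_j\partial_j(t_jf)-\vartheta f .$$
Multiply by $t_i$ and apply $\phi$. This gives
$$(d-1)\phi(t_if)=t_i\Big(\sum_j\partial_j\phi(t_jf)-\vartheta\phi(f)\Big)=(d-1)\,t_i\phi(f).\qquad∎$$

### 6.1. Full faithfulness

The functor is exact because $\Omega$ is Stein. Let $\phi:M_\tau\to M_{\tau'}$ be continuous and $G$-equivariant. By Lemma 6.1 it is $\mathcal O_{\rm rat}$-linear, hence $\mathcal O(\Omega)$-linear. So it comes from a horizontal $G$-equivariant map $\mathcal E_\tau\to\mathcal E_{\tau'}$.

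Such a map is a function $\mathcal M_H\to\mathrm{Hom}(\tau,\tau')$ that is geometrically locally constant, $G$-invariant and $D^\times$-equivariant. By (G4) it is constant, and its value lies in $\mathrm{Hom}_{D^\times}(\tau,\tau')$. This proves B(1). The corresponding statement for the bundles $\mathcal E_\tau$ is due to Taylor [T].

### 6.2. Irreducibility

Now let $d=2$, with coordinate $z$ on $\mathbb P^1$. Let $\tau$ be absolutely irreducible of dimension $>1$. Write $\mathcal E=\mathcal E_\tau$ and $M=M_\tau$. We use two facts, which also appear in [T].

**(a)** *$\mathcal E$ has no nonzero proper $G$-stable subbundle stable under the connection.* Geometrically, such a subbundle is a locally constant family of subspaces of $\tau$ over $\mathcal M_H$. By (G4) the family is constant, so it is a subrepresentation.

**(b)** *$\mathcal E^\vee$ has no nonzero horizontal section on $\Omega$.* By (G4), such a section takes values in the $\mathrm{SL}_1(D)$-invariants of $\tau^\vee$. These vanish because $\mathrm{SL}_1(D)$ is normal with abelian quotient.

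Let $M'\subset M$ be a nonzero closed $G$-stable subspace. The coherent subsheaf generated by $M'$ is stable under $G$ and the connection. By (a) it is $\mathcal E$. Hence $\mathcal O_{\rm rat}M'$ is dense in $M$.

The next lemma is where admissibility is used.

**Lemma 6.2.** *If $f\in M'$ vanishes at $x\in\Omega(E)$, then $f/(z-x)\in M'$.*

*Proof.* By Theorem A, $Q=M/M'$ is coadmissible. The centre acts by a smooth character, so $Q$ is also coadmissible for $\mathrm{SL}_2(O_F)$. It has trivial infinitesimal character.

Ardakov's localization theorem [A, Theorem C] says that localization is an equivalence from such modules to coadmissible equivariant modules over the sheaf of differential operators on the rigid $\mathbb P^1$. We need the following consequence. There is a sheaf $\mathcal Q$ of modules over differential operators, with Fréchet sections on affinoids in the standard charts. There is also an injective $\mathfrak g$-linear map $Q\to\Gamma(\mathbb P^1,\mathcal Q)$, continuous on each such affinoid.

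Put $f_1=f/(z-x)\in M$. We show that its image in $\mathcal Q$ vanishes locally.

Let $U\subset\Omega$ be affinoid. By Lemma 6.1, the map $M\to\mathcal Q(U)$ is $\mathcal O_{\rm rat}$-linear. It kills the dense subspace $\mathcal O_{\rm rat}M'$, so it is zero.

Let $U$ be an affinoid avoiding $x$ and $\infty$. By Lemma 6.1, the unit $z-x$ kills the image of $f_1$ in $\mathcal Q(U)$, so this image is zero.

If $U$ avoids $x$ and $0$, argue in the same way with the coordinate $z^{-1}$ and the identity $(1-xz^{-1})f_1=z^{-1}f$.

Affinoids of these three kinds cover $\mathbb P^1$. So $f_1$ maps to zero in $Q$. ∎

Suppose that $M'\ne M$. By Hahn–Banach there is a nonzero continuous linear form $\lambda$ on $M$ that kills $M'$. It extends continuously to $\mathcal E(\Omega(m))$ for some $m$. For $f\in M'$ define the Cauchy transform
$$C_f(x)=\lambda\big(f/(z-x)\big).$$
It is analytic on every closed disc of $\mathbb P^1$ disjoint from $\Omega(m)$.

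Its Taylor coefficients at $a\in F$ are $\lambda((z-a)^{-j-1}f)$, and those at $\infty$ are $-\lambda(z^jf)$, for $j\ge0$. Since $\lambda$ does not kill $\mathcal O_{\rm rat}M'$, partial fractions show that not all of these vanish. So some $C_f$ is nonzero on a closed disc $\Delta\subset\mathbb A^1$ that is centred in $F$ and disjoint from $\Omega(m)$.

The space $\Delta\cap\Omega$ is connected. Put
$$\mathcal K_0=\operatorname{Frac}\mathcal O(\Delta)\ \subset\ \mathcal K=\operatorname{Frac}\mathcal O(\Delta\cap\Omega).$$
Choose a $\mathcal K$-basis $f_1,\dots,f_r\in M'$ of the generic fibre $\mathcal E_{\mathcal K}$. Define $\omega\in\mathcal E^\vee_{\mathcal K}$ by $\langle\omega,f_i\rangle=C_{f_i}$. We claim that
$$\langle\omega,f\rangle=C_f\qquad\text{for all }f\in M'.\tag{6.1}$$

Write $f=\sum\varphi_if_i$ with $\varphi_i\in\mathcal K$. Let $x\in(\Delta\cap\Omega)(E)$ avoid the poles of the $\varphi_i$. Then $f-\sum\varphi_i(x)f_i$ lies in $M'$ and vanishes at $x$. Lemma 6.2 gives $C_f(x)=\sum\varphi_i(x)C_{f_i}(x)$. Such points $x$ include all but finitely many $E$-points of a small disc. So (6.1) follows from the identity theorem.

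Now consider
$$\mathcal N=\{\omega'\in\mathcal E^\vee_{\mathcal K}:\ \langle\omega',M'\rangle\subset\mathcal K_0\}.$$
It is nonzero by (6.1). Pairing with the $f_i$ embeds it in $\mathcal K_0^r$. It is stable under $\nabla_{d/dz}$ because $M'$ is. So $\mathcal N$ is a nonzero finite-dimensional differential module over $\mathcal K_0$.

Choose a basis $(\omega_j)$ of $\mathcal N$. Its connection matrix has finitely many poles in $\Delta$. Choose a point of $F\cap\Delta$ that is not a pole. By the $p$-adic Cauchy theorem, on a small disc $\Delta'$ about this point there are functions $a_j$, not all zero, such that $\sum a_j\omega_j$ is horizontal.

This is a meromorphic section of $\mathcal E^\vee$ on $\Delta'\cap\Omega$. It is nonzero because the matrix $(\langle\omega_j,f_i\rangle)$ has rank $\dim\mathcal N$. Being horizontal, it has no poles and no zeros.

Every $\Omega(m')$ has a $G$-translate inside $\Delta'\cap\Omega$. So $\mathcal E^\vee$ has a nonzero horizontal section on every $\Omega(m')$. The spaces of such sections are finite-dimensional, and their restriction maps are injective. Hence their inverse limit is nonzero, contrary to (b). Therefore $M'=M$, which proves B(2). ∎

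### 6.3. The Breuil–Strauch representations

Keep the hypotheses of §6.2. By [CDN, Théorème 0.4], after a finite extension of $E$,
$$H^1_{\rm dR}(\Omega,\mathcal E_\tau)\cong V_\tau\otimes\pi^* .$$
Here $V_\tau$ is two-dimensional, and $\pi$ is the supercuspidal representation attached to $\tau$ by the Jacquet–Langlands correspondence (up to contragredient, according to conventions).

For a line $\mathcal L\subset V_\tau$, let $\Pi(\tau,\mathcal L)$ be the strong dual of the preimage of $\mathcal L\otimes\pi^*$ in $H^0(\Omega,\mathcal E_\tau\otimes\Omega^1)$. This is the locally analytic counterpart of the representation $B(\pi,\mathcal L)$ of [P1].

**Corollary 6.3.** *For every $F$, the representation $\Pi(\tau,\mathcal L)$ is admissible of length exactly two. It is a nonsplit extension*
$$0\to\pi\to\Pi(\tau,\mathcal L)\to\Pi(\tau)\to0 .$$

*Proof.* By (b) applied to $\tau^\vee$, the connection is injective on $M_\tau$. Dualizing gives the exact sequence. Admissibility and the length follow from Theorems A and B.

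A splitting would give a nonzero $\mathfrak g$-invariant section of $\mathcal E_\tau\otimes\Omega^1$. But the stabilizer in $\mathfrak g$ of any geometric point acts on the fibre of this bundle by a nonzero character. So no such section exists. ∎
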